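\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\sj}{\mathsf j}
\newcommand{\eps}{\varepsilon}
\renewcommand{\a}{\alpha}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\im}{Im}

\title[Discrepancy of quadratic sequences]{Discrepancy of quadratic sequences:\\ exact metric order and limit law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the exact order of the discrepancy $D_N$ of the sequence $n^2\a \bmod 1$ for almost every $\a$: it is $O(\sqrt N\phi(\ln N))$ if and only if $\sum\phi(n)^{-4}$ converges. We also prove that $D_N/\sqrt N$ has a limit law, which is the distribution of an explicit function on a tower of covers of the space of planar lattices. The proof relates the large harmonics of the discrepancy to short lattice vectors and uses the equidistribution of long horocycles. For $n^2\a+n\beta$ we obtain the same criterion with exponent $6$.
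\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Weyl, if $a_n$ are distinct integers then $a_n\a$ is uniformly distributed modulo $1$ for almost every $\a$. The exact rate is understood at the two ends of the scale of growth. For $a_n=n$ it is given by continued fractions \cite{Kh}, and for lacunary $a_n$ by a law of the iterated logarithm \cite{Ph}. For polynomials of degree at least two, the power of $N$ in the error term is known \cite{Ba,AL}, but the logarithmic factor is not. We treat here the first of these cases, $a_n=n^2$. Write $e(t)=e^{2\pi it}$ and
\[
D_N(\a)=\sup_{I}\Big|\sum_{n=1}^N\chi_I(n^2\a)-N|I|\Big|,\qquad S_N(\a)=\sum_{n=1}^N e(n^2\a),
\]
where $I$ runs over the half-open arcs of $\T=\R/\Z$. The size of the Weyl sum $S_N$ was determined by Fiedler, Jurkat and K\"orner \cite[Theorem 2]{FJK}.

\begin{theo}\label{ThFJK}
Let $\phi$ be positive and nondecreasing. For almost every $\a$, the ratio $|S_N(\a)|/(\sqrt N\phi(\ln N))$ is bounded if and only if $\sum_n\phi(n)^{-4}<\infty$.
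\end{theo}

Koksma's inequality gives $|S_N(h\a)|\le 4hD_N(\a)$ for $h\ge1$. Hence, for almost every $\a$, we have $D_N\ge\sqrt N(\ln N)^{1/4}$ infinitely often. In the other direction, the general theorems of Erd\H os--Koksma \cite{EK} and Cassels \cite{Ca} give $D_N=O(\sqrt N(\ln N)^{5/2+\eps})$. R.~C.~Baker \cite{Ba} lowered $5/2$ to $3/2$, which is the best published bound we know of. One can reach $5/4$ by inserting the estimates of \cite{FJK} in the Erd\H os--Tur\'an inequality. That inequality, however, ignores the cancellation between harmonics and costs a factor $\ln N$. Our main result closes the gap.

\begin{theo}\label{ThMain}
Let $\phi$ be positive and nondecreasing. For almost every $\a$,
\[
\limsup_{N\to\infty}\frac{D_N(\a)}{\sqrt N\,\phi(\ln N)}=
\begin{cases}0&\text{if }\sum_n\phi(n)^{-4}<\infty,\\ \infty&\text{if }\sum_n\phi(n)^{-4}=\infty.\end{cases}
\]
\end{theo}

For example, $D_N=o(\sqrt N(\ln N)^{1/4}(\ln\ln N)^{1/4+\eps})$ almost everywhere for each $\eps>0$, and this fails for $\eps=0$. The same method describes the distribution of $D_N$.

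\begin{theo}\label{ThLaw}
(a) There are absolute constants $c,C>0$ such that
\begin{align}
\mes\{\a:\ \max_{M\le N}D_M(\a)>\lambda\sqrt N\}&\le C\lambda^{-4}\quad\text{for all }\lambda>0,\label{Upper}\\
\mes\{\a:\ D_N(\a)>\lambda\sqrt N\}&\ge c\lambda^{-4}\quad\text{for }1\le\lambda\le c\sqrt N.\label{Lower}
\end{align}

(b) If $\a$ is random with an absolutely continuous law, then $D_N(\a)/\sqrt N$ converges in distribution. The limit $\cL$ does not depend on the law of $\a$, and $\mathbb P(\cL>\lambda)\asymp\lambda^{-4}$ for $\lambda\ge1$.
\end{theo}

A formula for $\cL$ is given in Proposition \ref{PrLimit} of Section \ref{ScLimit}.

\begin{remark}
It follows that $N^{-p/2}\int D_N^p\,d\a$ has a finite positive limit for $0<p<4$, and that $\int D_N^4\,d\a\asymp N^2\ln N$. By Koksma's inequality, the upper bounds also hold for $\sum_{n\le N}f(n^2\a)-N\int f$, simultaneously for all $f$ of bounded variation.
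\end{remark}

\begin{remark}
For a single Weyl sum the limit law is due to Jurkat and Van Horne \cite{JVH}. Marklof \cite{M} derived it from the equidistribution of horocycles; see also \cite{CM}. Deviations of sufficiently smooth observables were studied by Flaminio and Forni \cite{FF}. These results do not reach the discrepancy, since the Fourier series of an arc is not absolutely convergent.
\end{remark}

A random linear term changes the exponent. Let $D_N(\a,\beta)$ and $S_N(\a,\beta)$ be defined as above with $n^2\a+n\beta$ in place of $n^2\a$. Fedotov and Klopp \cite{FK} proved that Theorem \ref{ThFJK} holds for $S_N(\a,\beta)$ and almost every $(\a,\beta)$ with the series $\sum\phi(n)^{-6}$.

\begin{theo}\label{ThBeta}
For almost every $(\a,\beta)$, the conclusion of Theorem \ref{ThMain} holds for $D_N(\a,\beta)$ with $\sum\phi(n)^{-4}$ replaced by $\sum\phi(n)^{-6}$.
\end{theo}

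We follow the scheme that Dolgopyat and Fayad \cite{DF} used for toral translations and convex bodies. One shows that a bounded number of harmonics carry the discrepancy, reads them off a lattice through the Dani correspondence, and lets this lattice equidistribute. In \cite{DF} the starting point is random, so the other harmonics can be discarded by Parseval's identity. Here we have a supremum over all arcs, and we need a bound in weak $L^4$, exactly where the fourth moment diverges.

Two observations deal with this. First, many harmonics can be very large at once only when their short vectors all come from one vector, and this is rare. Second, the fourth moment truncated in the cusp is almost independent of $N$, again by equidistribution. For the harmonics of size $H$ it can therefore be estimated with $N$ replaced by a power of $H$, where a crude count of points on quadrics is enough.

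\smallskip
\noindent{\bf Plan of the paper.} Section \ref{ScLimit} describes the limit law. Section \ref{ScHigh} reduces the upper bounds to an estimate for one dyadic block of harmonics. Section \ref{ScGeom} relates Weyl sums to lattices and treats the large values of a block. In Section \ref{ScOsc} we establish the cancellation inside a block and finish the proofs of Theorems \ref{ThMain} and \ref{ThLaw}. Section \ref{ScExt} contains the modifications needed for Theorem \ref{ThBeta}.

\section{The limit distribution}\label{ScLimit}

\subsection{Notation.}
We write $|\cdot|$ for the maximum norm of vectors and matrices, $\|t\|$ for the distance from $t$ to $\Z$, $(a,b)$ for the greatest common divisor when no confusion is possible, and $\osc f=\sup f-\inf f$. Implied constants are absolute unless a subscript shows otherwise. We disregard the null set of rational $\a$.

Let $G={\rm SL}(2,\R)$. To $g\in G$ we attach the lattice of row vectors $\Z^2g$. Let $\ell(g)$ be the norm of its shortest nonzero vector; by Minkowski's theorem $\ell(g)\le1$. Put
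\[
g_{N,\a}=\begin{pmatrix}1/N&N\a\\0&N\end{pmatrix},\qquad \ell_N(\a)=\ell(g_{N,\a}).
\]
Thus $\Z^2g_{N,\a}$ consists of the vectors $(q/N,N(q\a-p))$ with $p,q\in\Z$.

Let $\Gamma_m$ be the group of matrices in ${\rm SL}(2,\Z)$ whose bottom row is congruent to $(0,1)$ modulo $m$. The spaces $\cX_m=\Gamma_m\backslash G$ are finite covers of the space of lattices. Their Haar probability measures define a measure $\mu$ on the inverse limit $\cX$, taken with respect to divisibility.

\subsection{Theta functions.}
For $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ and $\im z>0$ let $\sj(g,z)=cz+d$ and $gz=(az+b)/(cz+d)$. Let $\vartheta(z)=\sum_{n\in\Z}e(n^2z)$. We use the classical fact that $\vartheta(hz)$ has weight $1/2$, level $4h$ and a quadratic character \cite{SS}. It implies that for each $\gamma\in\Gamma_4$ there is a holomorphic square root of $\sj(\gamma,\cdot)$ such that
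\begin{equation}\label{Modular}
\vartheta(h\cdot\gamma z)=\sj(\gamma,z)^{1/2}\vartheta(hz)\quad\text{for all $h\ge1$ with }\gamma\in\Gamma_{4h}.
\end{equation}

Fix a smooth nonincreasing function $\chi$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For integers $1\le j\le R$ set $w_{j,R}(t)=\chi(R|t|-j)$, and set $w_{0,R}=0$.

Let $w=w_{j,R}$ with $j\ge1$. The function equal to $e^{2\pi s}w(\sqrt s)$ for $s\ge0$ and to $e^{2\pi s}\chi(-s)$ for $s\le0$ is smooth and supported in $[-1,4]$. Its $k$-th derivative is $O_k(R^{2k})$. Hence its Fourier transform $W$ satisfies
\begin{equation}\label{Weight}
w(t)=\int W(\xi)e((\xi+i)t^2)\,d\xi,\qquad \int|W(\xi)|(1+|\xi|)^k d\xi\ll_kR^{2k+4}.
\end{equation}
For $j=0$ take $W=0$. Define
\[
\Theta^w_h(g)=\int W(\xi)\,\sj(g,z_\xi)^{-1/2}\,\vartheta(h\cdot gz_\xi)\,d\xi,\qquad z_\xi=\frac{\xi+i}{h},
\]
using the same holomorphic root of $\sj(g,\cdot)$ for every $h$. The sequence $(\Theta_h^w(g))_{h\ge1}$ is thus defined up to one common sign. It has the following properties.

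\begin{itemize}
\item[(T1)] With the positive root of $\sj(g_{N,\a},z)=N$,
\[
\Theta^w_h(g_{N,\a})=N^{-1/2}\sum_{n\in\Z}w(n/N)e(hn^2\a).
\]
\item[(T2)] If $\gamma\in\Gamma_{4m}$, then $(\Theta^w_h(\gamma g))_{h|m}=\pm(\Theta^w_h(g))_{h|m}$.
\item[(T3)] On the set $|g|\le P$, the function $\Theta_h^w$ and its first derivatives are $O((PhR)^{O(1)})$, for a locally continuous choice of the sign.
\end{itemize}
Indeed, (T1) follows from \eqref{Weight} and $g_{N,\a}z=\a+z/N^2$. Property (T2) follows from \eqref{Modular} and $\sj(\gamma g,z)=\sj(\gamma,gz)\sj(g,z)$. For (T3), note that $|\sj(g,z_\xi)|^{\pm1}$ and $(\im gz_\xi)^{-1}$ are bounded polynomially in $Ph(1+|\xi|)$. It remains to use \eqref{Weight} and the trivial bound $|\vartheta(z)|+|\vartheta'(z)|\ll1+(\im z)^{-3/2}$.

\subsection{The limit law.}
For an integer $K\ge1$ let $w=w_{K,K}$, which approximates the indicator of $[-1,1]$, and set
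\[
\cL_K(g)=\frac1{2\pi}\osc_{x\in\T}\ \sum_{h=1}^K\frac{\im\big(e(hx)\Theta_h^w(g)\big)}{h}.
\]
By (T2) this is a continuous function on $\cX_{4K!}$, and hence a function on $\cX$.

\begin{prop}\label{PrLimit}
The functions $\cL_K$ converge in $\mu$-measure to a function $\cL$ on $\cX$. The limit in Theorem \ref{ThLaw}(b) is the distribution of $\cL$ under $\mu$.
\end{prop}

\section{High harmonics}\label{ScHigh}

\subsection{}
For a function $f$ on a probability space and $p>1$ let
\[
[f]_p=\sup_E\ \mes(E)^{\frac1p-1}\int_E|f|.
\]
This is a norm, and it is comparable to $\sup_{\lambda>0}\lambda\mes\{|f|>\lambda\}^{1/p}$. We only use $p=4$ and $p=6$.

Given integers $H,N\ge1$ and numbers $|c_h|\le1$, define the block
\[
B_M(x,\a)=\frac1{H\sqrt N}\sum_{H\le h<2H}c_he(hx)S_M(h\a),\qquad B^*(\a)=\max_{M\le N}\sup_x|B_M(x,\a)|.
\]
The following estimate is the core of the paper. It is proved in Section \ref{SSBlock}.

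\begin{prop}\label{PrBlock}
Let $\eta=1/600$. If $H\le N^{2/3}$, then $[B^*]_4\ll H^{-\eta}$.
\end{prop}

\subsection{}\label{SSFourier}
Let $\psi(y)=y-\lfloor y\rfloor-\frac12$ and $\Psi_M(x)=\sum_{n\le M}\psi(n^2\a+x)$. Since $\chi_{[a,b)}(y)-(b-a)=\psi(y-b)-\psi(y-a)$, we have $D_M=\osc\Psi_M$.

\begin{lemma}\label{LmFourier}
Proposition \ref{PrBlock} implies that $[\max_{M\le N}D_M]_4\ll\sqrt N$, and that for every $K\ge1$
\begin{equation}\label{Trunc}
\limsup_{N\to\infty}\frac1{\sqrt N}\Big[D_N-\osc_x\sum_{h=1}^K\frac{\im(e(hx)S_N(h\a))}{\pi h}\Big]_4\ll K^{-\eta}.
\end{equation}
\end{lemma}

\begin{proof}
By Vaaler's theorem \cite[Theorem 18]{V}, there are numbers $0\le b_J(h)\le1$, with $b_J(h)\to1$ as $J\to\infty$ for fixed $h$, such that
\[
\Big|\psi(y)+\sum_{h=1}^J b_J(h)\frac{\sin2\pi hy}{\pi h}\Big|\le\frac1{2J+2}\sum_{|h|\le J}\Big(1-\frac{|h|}{J+1}\Big)e(hy).
\]
Take $J=\lfloor N^{2/3}\rfloor$ and sum over $y=n^2\a+x$, $n\le M$. For $M\le N$ this gives
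\begin{multline*}
\Big|\Psi_M(x)+\sum_{h=1}^Jb_J(h)\frac{\im(e(hx)S_M(h\a))}{\pi h}\Big|\\
\le\frac NJ+\frac1J\Big|\sum_{h=1}^J\Big(1-\frac h{J+1}\Big)e(hx)S_M(h\a)\Big|.
\end{multline*}
Split both sums into dyadic blocks and apply Proposition \ref{PrBlock}. After taking the supremum over $M$ and $x$, the right side has norm
\[
\ll \frac NJ+\frac{\sqrt N}J\sum_{2^i\le J}2^{i(1-\eta)}=o(\sqrt N).
\]
For any $K\ge0$, the terms $h>K$ of the sum on the left have norm $\ll(K+1)^{-\eta}\sqrt N$. The case $K=0$ gives the first claim. For fixed $K\ge1$, replacing $b_J(h)$ by $1$ in the terms $h\le K$ costs $o(\sqrt N)$, which gives \eqref{Trunc}.
\end{proof}

\section{Weyl sums and the space of lattices}\label{ScGeom}

\subsection{}
We use the following bound \cite[Theorem 6]{FJK}. If $(p,q)=1$, $q\geq1$ and $|\a-p/q|\le q^{-2}$, then for every $\beta\in\R$ and every set $I$ of at most $L$ consecutive integers
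\begin{equation}\label{HL}
\Big|\sum_{n\in I}e(n^2\a+n\beta)\Big|\ll\frac L{\sqrt q}+\sqrt q.
\end{equation}

\begin{lemma}\label{LmShort}
The left side of \eqref{HL} is at most $C_0\sqrt{L/\ell_L(\a)}$, where $C_0\ge1$ is absolute. Moreover, for all integers $h,L\ge1$ and all $\eps>0$,
\begin{equation}\label{Cusp}
\mes\{\a:\ell_L(h\a)<\eps\}\le2\eps^2,\qquad\text{so that}\quad[\ell_L(h\a)^{-1/2}]_4\ll1.
\end{equation}
\end{lemma}

\begin{proof}
Let $q\le L<q'$ be consecutive denominators of convergents of $\a$. Applying \eqref{HL} with $q$ and with $q'$ bounds the sum by $O(\sqrt L\min(L/q,q'/L)^{1/2})$. Since $\|q\a\|\le1/q'$, we have $\ell_L(\a)\le\max(q/L,L/q')$. This proves the first claim.

If $\ell_L(h\a)<\eps\le1$, then $\|qh\a\|<\eps/L$ for some $1\le q<\eps L$. Each $q$ contributes measure at most $2\eps/L$.
\end{proof}

\subsection{Simultaneous short vectors.}\label{SSLarge}
Let $\sigma(q)=\sum_{d|q}d^{-1/2}$. Counting the multiples of each divisor of $q$ gives
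\begin{equation}\label{Gcd}
\frac1H\sum_{H\le h<2H}(h,q)^{1/2}\le2\sigma(q).
\end{equation}
We also need that for every integer $k\ge1$ and all $Y>0$
\begin{equation}\label{Sigma}
\sum_{q:\ q\le Y\sigma(q)^2}\sigma(q)^k\ll_kY.
\end{equation}
To see this, write $\sigma(q)^k=\sum_{d|q}f(d)$, where $f$ is multiplicative and $0\le f(p^i)\ll_kp^{-i/2}$. Then $\sum f(d)/d<\infty$, so $\sum_{q\le Y}\sigma(q)^k\ll_kY$ for every $k$. The terms $q>Y$ in \eqref{Sigma} therefore add up to at most $Y^2\sum_{q>Y}\sigma(q)^{k+4}q^{-2}\ll_kY$.

\begin{lemma}\label{LmLarge}
If $\lambda\ge3C_0H^{1/4}$, then $\mes\{B^*>\lambda\}\ll H^{-1}\lambda^{-4}$.
\end{lemma}

\begin{proof}
Put $\ell_h=\ell_N(h\a)$ and $\eps=4C_0^2\lambda^{-2}<1/2$, and let $\cH$ be the set of $h\in[H,2H)$ with $\ell_h\le\eps$. By Lemma \ref{LmShort}, the indices outside $\cH$ contribute at most $\lambda/2$ to $B^*$. So $B^*>\lambda$ implies
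\begin{equation}\label{Many}
\frac{C_0}H\sum_{h\in\cH}\ell_h^{-1/2}>\frac\lambda2.
\end{equation}

For $h\in\cH$ let $(q_h/N,N(q_hh\a-p_h))$, with $q_h\ge1$, be a shortest vector of $\Z^2g_{N,h\a}$. Then
\[
v_h=\big(hq_h/N,\ N(hq_h\a-p_h)\big)
\]
belongs to $\Z^2g_{N,\a}$ and to the box $[-2H\eps,2H\eps]\times[-\eps,\eps]$. The determinant of two such vectors is an integer of modulus at most $4H\eps^2<1$. Hence all the $v_h$ are multiples of one primitive vector $(q/N,\pm N\|q\a\|)$ with $q\ge1$.

If $v_h$ is the $j$-th multiple, then $hq_h=jq$. Thus $j\ge h/(h,q)$ and $q_h\ge q/(h,q)$, which gives
\begin{equation}\label{Rho}
\ell_h\ge\frac{\rho}{(h,q)}\quad(h\in\cH),\qquad\text{where }\rho=\max\Big(\frac qN,\ HN\|q\a\|\Big).
\end{equation}
Now \eqref{Many} and \eqref{Gcd} yield $\rho\le16C_0^2\sigma(q)^2\lambda^{-2}$. With $Y=16C_0^2N\lambda^{-2}$ this means
\begin{equation}\label{Arcs}
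q\le Y\sigma(q)^2,\qquad\|q\a\|\le\frac{Y\sigma(q)^2}{HN^2}.
\end{equation}
By \eqref{Sigma}, the set of $\a$ that satisfy \eqref{Arcs} for some $q$ has measure $\ll Y^2H^{-1}N^{-2}\ll H^{-1}\lambda^{-4}$.
\end{proof}

\subsection{}
Next we smooth the cutoff. Let $R\le N$ and $L=\lceil N/R\rceil$. For $M\le N$ put $j=\lfloor MR/N\rfloor$ and $w=w_{j,R}$. On the integers $n\ge1$, the difference between $w(n/N)$ and the indicator of $n\le M$ has bounded variation, and it is supported on at most $L$ consecutive integers. Hence (T1), summation by parts and Lemma \ref{LmShort} give
\begin{equation}\label{Smooth}
\Big|\frac{S_M(h\a)}{\sqrt N}-\frac12\Theta^w_h(g_{N,\a})\Big|\ll R^{-1/2}\ell_L(h\a)^{-1/2}.
\end{equation}
The term $n=0$ in (T1) is absorbed in the right side.

\subsection{Long horocycles on congruence covers.}
The curve $\a\mapsto g_{N,\a}$ is a closed horocycle in $\cX_m$. If $\Phi$ is bounded and continuous on $\cX_m$ and $p$ is a probability density on $[0,1]$, then
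\begin{equation}\label{Equi}
\lim_{N\to\infty}\int_0^1\Phi(g_{N,\a})p(\a)\,d\a=\int\Phi\,d\mu.
\end{equation}
This is due to Sarnak \cite{Sa} for $p=1$; see \cite[Theorem 5.8]{MS} for the general case. We also need a rate that is polynomial in the level $m$. It comes from the classical unfolding argument behind \cite{Sa}, which we include in order to keep track of $m$.

\begin{lemma}\label{LmRate}
Let $\Phi$ be a left $\Gamma_m$-invariant function on $G$ such that $|\Phi(g)|\le A$ and $|\Phi(gu)-\Phi(g)|\le A|u-{\rm Id}|$ for all $g,u\in G$. There is a number $I(\Phi)$ such that for all $N\ge2$
\[
\int_0^1\Phi(g_{N,\a})\,d\a=I(\Phi)+O(Am^2N^{-1/20}).
\]
\end{lemma}

\begin{proof}
Let $\kappa(v)=\max(0,2-|v|)$ and $\Omega(g)=\sum_v\kappa(vg)$, where $v$ runs over the primitive vectors of $\Z^2$. Then $\Omega\ge1$, and $\Omega$ is left ${\rm SL}(2,\Z)$-invariant. A unimodular planar lattice has $O(1)$ primitive vectors of norm at most $4$. So $\tilde\Phi=\Phi/\Omega$ satisfies the hypotheses of the lemma with $O(A)$ in place of $A$. Writing $\Phi=\Omega\tilde\Phi$ and using periodicity in $\a$, we find that the integral equals
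\[
\sum_{q\ne0}\ \sum_{\substack{p\bmod q\\(p,q)=1}}\ \int_\R\kappa\big(q/N,N(q\a+p)\big)\tilde\Phi(g_{N,\a})\,d\a.
\]
Complete $(q,p)$ to $\gamma=\left(\begin{smallmatrix}r&s\\q&p\end{smallmatrix}\right)\in{\rm SL}(2,\Z)$ with $0\le r<|q|$. As $p$ runs over the reduced residues modulo $q$, so does $r$. We have
\[
\gamma g_{N,\a}=k(x,y,t):=\begin{pmatrix}x&(xt-1)/y\\y&t\end{pmatrix},\quad x=\frac rN,\quad y=\frac qN,\quad t=N(q\a+p).
\]
The bottom row of $\gamma^{-1}$ is $(-q,r)$. Hence the coset $\Gamma_m\gamma^{-1}$ depends only on $v=(r,q)\bmod m$; let $\gamma_v$ be a representative of it. Changing variables from $\a$ to $t$, the integral becomes
\begin{equation}\label{Riemann}
\frac1{N^2}\sum_{(r,q)\text{ primitive}}f_{(r,q)\bmod m}\Big(\frac rN,\frac qN\Big).
\end{equation}
Here $f_v$ vanishes outside the region $0\le x<|y|\le2$, and inside it
\[
f_v(x,y)=\frac1{|y|}\int\kappa(y,t)\,\tilde\Phi(\gamma_vk(x,y,t))\,dt.
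\]
These functions do not depend on $N$, and $|f_v|\ll A/|y|$.

Let $\delta=N^{-1/20}$. The points with $|y|<\delta$ contribute $O(A\delta)$ to \eqref{Riemann}. On the rest of the region, $k^{-1}=O(\delta^{-1})$ and the derivatives of $k$ are $O(\delta^{-2})$, so $f_v$ has Lipschitz constant $O(A\delta^{-4})$. Cover this part by $O(\delta^{-10})$ squares of side $\delta^5$. Discarding the squares that meet its boundary, and replacing $f_v$ by a constant on each of the others, costs $O(A\delta)$.

Let $v$ be a primitive class modulo $m$ and $\Delta$ one of the remaining squares. By M\"obius inversion, the number of primitive vectors of class $v$ in $N\Delta$ is
\[
c_mN^2\,{\rm area}(\Delta)+O(N\ln N),\qquad c_m=m^{-2}\prod_{p\nmid m}(1-p^{-2}).
\]
Thus \eqref{Riemann} equals $c_m\sum_v\iint f_v+O(A\delta+Am^2\delta^{-11}N^{-1}\ln N)$, and the lemma follows.
\end{proof}

\section{Cancellation between harmonics}\label{ScOsc}

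\subsection{}\label{SSCount}
Let $\cN(H,N)$ be the number of integer solutions of
\begin{equation}\label{System}
h_1+h_2=h_3+h_4,\qquad h_1n_1^2+h_2n_2^2=h_3n_3^2+h_4n_4^2
\end{equation}
with $H\le h_i<2H$ and $|n_i|\le2N$. The divisor bound gives $\cN\ll_\eps H^3N^{2+\eps}$, and we need to save a power of $H$. Sharp results for general quadric surfaces can be found in \cite{BHB}. For our purpose a standard covering by lattices is enough.

\begin{lemma}\label{LmCount}
If $H\le N^{2/3}$, then $\cN(H,N)\ll_\eps H^{3-1/64}N^{2+\eps}$.
\end{lemma}

\begin{proof}
In this proof the constants may depend on $\eps$, and $\eps$ may change from line to line. We may assume $H\ge2$.

Fix $h_1,\dots,h_4$ with $s=h_1+h_2=h_3+h_4$, and put
\begin{align*}
y&=n_1-n_2,& U&=h_1n_1+h_2n_2=sn_2+h_1y,\\
z&=n_3-n_4,& V&=h_3n_3+h_4n_4=sn_4+h_3z.
\end{align*}
These four numbers determine $n_1,\dots,n_4$. After multiplication by $s$, the second equation in \eqref{System} reads
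\begin{equation}\label{Factor}
(U-V)(U+V)=F(y,z),\qquad F(y,z):=h_3h_4z^2-h_1h_2y^2.
\end{equation}
There are $O(N)$ pairs $(y,z)$ with $F(y,z)=0$, and each of them gives $O(N)$ solutions. If $F(y,z)\ne0$, a solution is determined by $(y,z)$ and the divisor $k=U-V$ of $F(y,z)$. This divisor satisfies
\begin{equation}\label{Cong}
|k|\le16HN,\qquad k\equiv E(y,z):=h_1y-h_3z\pmod s.
\end{equation}
In particular, each quadruple $(h_i)$ gives $O(N^{2+\eps})$ solutions.

Let $Q=H^{1/64}$. Call the quadruple \emph{regular} if $(h_i,h_j)\le Q$ for $i\ne j$ and no $h_i$ is divisible by a square larger than $Q^2$. Any three of the $h_i$ determine the fourth, so $O(H^3/Q)$ quadruples are not regular. It remains to show that a regular quadruple gives $O(N^{2+\eps}/Q)$ solutions.

For a regular quadruple, the largest square dividing $h_1h_2h_3h_4$ is at most $Q^{20}$. So this product is not a square, and $F$ vanishes only at the origin, which gives $O(N)$ solutions. The pairs $(y,z)\neq0$ whose greatest common divisor $d$ exceeds $Q$ give $O(N^\eps\sum_{d>Q}N^2/d^2)=O(N^{2+\eps}/Q)$ solutions.

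In the remaining case write $(y,z)=dv$ with $v$ primitive and $d\le Q$. Write $k=\pm k_0k_1$ with $k_0=(k,d^2)$, so that $k_1$ divides $F(v)$. Fix $d$, $k_0$ and the sign, in at most $2Q^3$ ways. We have to count the pairs $(k_1,v)$ with
\begin{equation}\label{Pairs}
1\le k_1\le16HN,\quad|v|\le4N,\quad k_1\mid F(v),\quad dE(v)\equiv\pm k_0k_1\pmod s.
\end{equation}

The vector $v$ lies in the lattice $\Lambda=\Z v+k_1\Z^2$. This lattice has index $k_1$, and $k_1$ divides all values of $F$ on it. For given $k_1$, such lattices correspond to the zeros of $F$ on the projective line over $\Z/k_1\Z$. A congruence $ax^2\equiv b$ modulo a power of a prime $p$ has at most $4p^{\lfloor\nu/2\rfloor}$ solutions, where $p^\nu$ is the exact power of $p$ dividing $ab$. By the Chinese remainder theorem, there are $O(Q^{10}N^\eps)$ lattices for each $k_1$.

Inside $\Lambda$, the last condition in \eqref{Pairs} selects at most one coset of the kernel $\Lambda'$ of $v\mapsto dE(v)\bmod s$. The image of this map contains $dk_1h_1$, and $(s,h_1)=(h_2,h_1)\le Q$. Therefore
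\[
\det\Lambda'\ge\frac{k_1s}{Q^2(s,k_1)}.
\]
Let $\ell(\Lambda)$ be the norm of the shortest nonzero vector of $\Lambda$. The number of points of the coset with $|v|\le4N$ is then
\begin{equation}\label{Three}
\ll\frac{N^2Q^2(s,k_1)}{k_1H}+\frac N{\ell(\Lambda)}+1.
\end{equation}

We sum \eqref{Three} over $(k_1,\Lambda)$. The first term gives $O(Q^{12}N^{2+\eps}/H)$ and the third gives $O(Q^{10}HN^{1+\eps})$. For the second, note that $\ell(\Lambda)\le\sqrt{k_1}\le4\sqrt{HN}$. A nonzero vector $v'$ of at most this norm belongs to $\Lambda$ for $O(Q^{10}N^\eps)$ pairs $(k_1,\Lambda)$, because $k_1$ must divide $F(v')\ne0$. So the second term gives
\[
\ll Q^{10}N^{1+\eps}\sum_{0<|v'|\le4\sqrt{HN}}|v'|^{-1}\ll Q^{10}H^{1/2}N^{3/2+\eps}.
\]
Since $N\ge H^{3/2}$, all three sums are $O(Q^{12}H^{-1/4}N^{2+\eps})$. Multiplying by $2Q^3$ and using $H^{1/4}=Q^{16}$, we obtain $O(N^{2+\eps}/Q)$.
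\end{proof}

\subsection{}
The factor $N^\eps$ in Lemma \ref{LmCount} is too large when $H$ is small compared with $N$. We remove it by comparing two horocycles. For $w=w_{j,R}$ with $R\le H$ let
\[
P_w(x,g)=\frac1H\sum_{H\le h<2H}c_he(hx)\Theta_h^w(g).
\]

\begin{lemma}\label{LmFourth}
If $H\le N^{2/3}$, then
\[
\int_{\{\ell_N(\a)\ge1/H\}}\sup_x|P_w(x,g_{N,\a})|^4\,d\a\ll H^{-1/100}.
\]
\end{lemma}

\begin{proof}
Let $\varphi(g)=\min(1,\max(0,2H\ell(g)-1))$. This function equals $1$ when $\ell(g)\ge1/H$ and vanishes when $\ell(g)\le1/(2H)$. Keeping $H$, $w$ and the $c_h$ fixed, define
\[
\mathcal V(N)=\int_0^1\varphi(g_{N,\a})\int_0^1|P_w(x,g_{N,\a})|^4\,dx\,d\a.
\]
The trigonometric polynomial $P_w^2$ has at most $2H$ terms, so $\sup_x|P_w|^4\le2H\int|P_w|^4dx$ by the Cauchy--Schwarz inequality. It is therefore enough to prove $\mathcal V(N)\ll H^{-1-1/100}$.

Replacing $\varphi$ by $1$ and using (T1) and Lemma \ref{LmCount}, we get
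\begin{equation}\label{Crude}
\mathcal V(N)\le H^{-4}N^{-2}\cN(H,N)\ll_\eps H^{-1-1/64}N^\eps\qquad(N\ge H^{3/2}).
\end{equation}

On the other hand, integration in $x$ gives
\[
\mathcal V(N)=\frac1{H^4}\sum_{h_1+h_2=h_3+h_4}c_{h_1}c_{h_2}\overline{c_{h_3}c_{h_4}}\int_0^1\Phi_{\bf h}(g_{N,\a})\,d\a,
\]
where $\Phi_{\bf h}=\varphi\,\Theta^w_{h_1}\Theta^w_{h_2}\overline{\Theta^w_{h_3}\Theta^w_{h_4}}$. By (T2), $\Phi_{\bf h}$ is a well defined function invariant under $\Gamma_m$, with $m=4h_1h_2h_3h_4\le64H^4$.

We claim that $\Phi_{\bf h}$ satisfies the hypotheses of Lemma \ref{LmRate} with $A\ll H^{O(1)}$. Only those $g$ with $\ell(g)\ge1/(4H)$ need to be considered. Choosing a reduced basis, we can write such a $g$ as $\gamma g_0$ with $\gamma\in{\rm SL}(2,\Z)$ and $|g_0|\ll H$. A primitive vector modulo $m$ lifts to a primitive integer vector of norm $O(m^2)$, so the coset $\Gamma_m\gamma$ contains a matrix of norm $O(m^2)$. We may thus assume $|g|\ll H^9$. The claim now follows from (T3) and from $|\ell(gu)-\ell(g)|\ll|u-{\rm Id}|$, which holds for $u$ near the identity.

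By Lemma \ref{LmRate} there is an absolute integer constant $C_1\ge2$ such that, with $N_0=(2H)^{C_1}$,
\[
|\mathcal V(N)-\mathcal V(N_0)|\ll H^{-2}\qquad\text{for all }N\ge N_0.
\]
For $H^{3/2}\le N\le N_0$, the bound \eqref{Crude} with $\eps=1/(200C_1)$ gives $\mathcal V(N)\ll H^{-1-1/100}$. Hence the same bound holds for $N>N_0$.
\end{proof}

\subsection{Proof of Proposition \ref{PrBlock}.}\label{SSBlock}
We must show that $\mes\{B^*>\lambda\}\ll H^{-1/150}\lambda^{-4}$ for all $\lambda>0$. By Lemma \ref{LmLarge} we may assume $\lambda<3C_0H^{1/4}$. Take $R=\lceil H^{1/300}\rceil$. By \eqref{Smooth} and \eqref{Cusp},
\[
B^*(\a)\le\max_{1\le j\le R}\sup_x|P_{w_{j,R}}(x,g_{N,\a})|+\cR(\a),\qquad[\cR]_4\ll R^{-1/2}.
\]
The set $\{\ell_N<1/H\}$ has measure at most $2H^{-2}\ll H^{-1}\lambda^{-4}$. On its complement we apply Lemma \ref{LmFourth} to each $j$. This yields
\[
\mes\{B^*>\lambda\}\ll\big(H^{-1}+RH^{-1/100}+R^{-2}\big)\lambda^{-4}\ll H^{-1/150}\lambda^{-4}.
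\]
The proposition is proved. \hfill$\Box$

\subsection{Proof of Theorem \ref{ThMain}.}\label{SSMain}
Proposition \ref{PrBlock} and Lemma \ref{LmFourier} give \eqref{Upper}. Suppose that $\sum\phi(n)^{-4}<\infty$, and let $\eps>0$. By \eqref{Upper}, the sets
\[
\Big\{\a:\ \max_{M\le2^{k+1}}D_M(\a)>\eps\,2^{k/2}\phi(k\ln2)\Big\},\qquad k\ge1,
\]
have summable measures. By the Borel--Cantelli lemma the upper limit is almost everywhere at most $\eps$, and hence it is $0$. If the series diverges, the result follows from Theorem \ref{ThFJK} and $|S_N|\le4D_N$. \hfill$\Box$

\subsection{Proof of Theorem \ref{ThLaw} and Proposition \ref{PrLimit}.}
We first prove \eqref{Lower}. Let $c_1>0$ be a small absolute constant. Suppose that $\a=p/q+\delta$ with $(p,q)=1$, $1\le q\le c_1N$ and $|\delta|\le c_1N^{-2}$. Take $h=2$ if $q\equiv2\pmod4$, and $h=1$ otherwise. Then the Gauss sum $\mathcal G=S_q(hp/q)$ has modulus at least $\sqrt q$.

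By \eqref{HL} and periodicity, $S_M(hp/q)=M\mathcal G/q+O(\sqrt q)$ for all $M$. Summation by parts gives
\[
S_N(h\a)=\frac{\mathcal G}q\sum_{n\le N}e(h\delta n^2)+O(\sqrt q).
\]
For $c_1$ small, this has modulus at least $N/(4\sqrt q)$, and Koksma's inequality gives $D_N(\a)\ge c_1N/\sqrt q$.

Now let $1\le\lambda\le c_1\sqrt N/2$ and $Q=c_1^2N/(4\lambda^2)\ge1$. The arcs $|\a-p/q|\le c_1N^{-2}$ with $q\le Q$ are disjoint. Their total measure is $\gg Q^2N^{-2}\gg\lambda^{-4}$, and $D_N\ge2\lambda\sqrt N$ on them. This proves \eqref{Lower} and completes part (a).

We turn to the limit law. Combining \eqref{Trunc} with \eqref{Smooth} for $M=N$ and $R=K$, and using \eqref{Cusp}, we obtain
\begin{equation}\label{Approx}
\limsup_{N\to\infty}\Big[\frac{D_N(\a)}{\sqrt N}-\cL_K(g_{N,\a})\Big]_4\ll K^{-\eta}+K^{-1/2}\ln(2K)\ll K^{-\eta}.
\end{equation}
For $K<K'$ and $t>0$, the set $\{|\cL_K-\cL_{K'}|>t\}$ is open in $\cX_{4K'!}$. By \eqref{Equi} and \eqref{Approx}, its $\mu$-measure is $O(K^{-4\eta}t^{-4})$. So $\cL_K$ is a Cauchy sequence in measure; let $\cL$ be its limit.

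Let $\a$ have an absolutely continuous law. By \eqref{Equi}, for fixed $K$ the variable $\cL_K(g_{N,\a})$ converges in distribution to $\cL_K$. By \eqref{Approx} and absolute continuity, it differs from $D_N/\sqrt N$ by a quantity that tends to $0$ in probability as $N\to\infty$ and then $K\to\infty$. Hence $D_N/\sqrt N$ converges in distribution to $\cL$. The estimate for the tail of $\cL$ follows by letting $N\to\infty$ in part (a). \hfill$\Box$

\section{Extension to a random linear term}\label{ScExt}

In this section we prove Theorem \ref{ThBeta}. Measures and norms now refer to $(\a,\beta)\in\T^2$, and the blocks $B_M$, $B^*$ are formed with $S_M(h\a,h\beta)$.

\subsection{}
Let $T_N(\a,\beta)=N^{-1/2}\max_{M\le N}|S_M(\a,\beta)|$. Lemma \ref{LmShort} can be refined as follows.

\begin{lemma}\label{LmBeta}
Let $(q/N,N\theta)$, with $q\ge1$ and $\theta=q\a-p$, be a shortest vector of $\Z^2g_{N,\a}$, and let $\ell=\ell_N(\a)$. Then
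\[
T_N(\a,\beta)\ll\frac{\sqrt\ell}{\ell+\|q\beta\|}.
\]
Consequently $\int_0^1T_N(\a,\beta)^3d\beta\ll\ell_N(\a)^{-1/2}$ and $[T_N]_6\ll1$.
\end{lemma}

\begin{proof}
If $\|q\beta\|\le4\ell$, the bound is contained in Lemma \ref{LmShort}. Assume that $\|q\beta\|>4\ell$. We have $(p,q)=1$, $q\le N\ell$ and $|\theta|\le\ell/N\le1/q$. So by \eqref{HL} any sum over at most $q$ consecutive integers is $O(\sqrt q)$. Writing $n=qm+r$, we get
\[
S_M(\a,\beta)=\sum_{0\le m<\lfloor M/q\rfloor}e(q\theta m^2+q\beta m)\,f(m)+O(\sqrt q),
\]
where $f(t)=\sum_{r=1}^qe(r^2\a+r(\beta+2t\theta))$.

By \eqref{HL} and summation by parts, $f\ll\sqrt q$ and $f'\ll|\theta|q^{3/2}$. Thus the variation of $f$ on $[0,N/q]$ is $O(\sqrt q)$. On that interval the derivative of $q\theta t^2+q\beta t$ is monotone, and it stays at distance at least $\|q\beta\|-2\ell\ge\|q\beta\|/2$ from $\Z$. The Kusmin--Landau inequality and summation by parts give
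\[
S_M\ll\frac{\sqrt q}{\|q\beta\|}\le\frac{\sqrt{N\ell}}{\|q\beta\|},
\]
as claimed.

The bound for the third moment follows by integration. Finally, $T_N>\lambda$ forces $\ell\ll\lambda^{-2}$ and $\|q\beta\|\ll\lambda^{-2}$. By \eqref{Cusp} this event has measure $O(\lambda^{-6})$.
\end{proof}

\subsection{}
The analogue of Proposition \ref{PrBlock} does not need Lemma \ref{LmRate}, because averaging over $\beta$ makes the fourth moment converge.

\begin{prop}\label{PrBlock6}
If $H\le N^{2/3}$, then $[B^*]_6\ll H^{-1/48}$.
\end{prop}

\begin{proof}
We show that $\mes\{B^*>\lambda\}\ll H^{-1/8}\lambda^{-6}$.

Suppose first that $\lambda\ge3C_0H^{1/4}$, and keep the notation of Lemma \ref{LmLarge}. That proof used only Lemma \ref{LmShort}, which is uniform in $\beta$. So if $B^*(\a,\beta)>\lambda$, then $\a$ satisfies \eqref{Rho} and \eqref{Arcs} for some $q$ that depends only on $\a$, and
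\[
\frac1H\sum_{h\in\cH}T_N(h\a,h\beta)>\frac\lambda2.
\]
For such an $\a$, Lemma \ref{LmBeta}, \eqref{Rho} and \eqref{Gcd} bound the $L^3(d\beta)$ norm of the left side by
\[
\frac{O(1)}H\sum_{h\in\cH}\ell_h^{-1/6}\ll\sigma(q)\rho^{-1/6}.
\]
The set of relevant $\beta$ therefore has measure $O(\lambda^{-3}\sigma(q)^3(HN\|q\a\|)^{-1/2})$. We integrate over the $\a$ allowed by \eqref{Arcs} and use \eqref{Sigma}:
\[
\mes\{B^*>\lambda\}\ll\frac{Y^{1/2}}{\lambda^3HN^{3/2}}\sum_{q\le Y\sigma(q)^2}\sigma(q)^4\ll\frac1{H\lambda^6}.
\]

Suppose now that $\lambda<3C_0H^{1/4}$. Let $R=\lceil H^{1/4}\rceil$, $L=\lceil N/R\rceil$, and $M_j=\lfloor jN/R\rfloor$ for $0\le j\le R$. Then $B^*\le\max_j\sup_x|B_{M_j}|+\max_j\cR_j$, where
\[
\cR_j=\frac{\sqrt{L/N}}{H}\sum_{H\le h<2H}T_L\big(h\a,\ h(\beta+2M_j\a)\big).
\]
The map $(\a,\beta)\mapsto(h\a,h(\beta+2M_j\a))$ preserves the measure. So $[\cR_j]_6\ll R^{-1/2}$ by Lemma \ref{LmBeta}, and
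\[
\mes\{\max_j\cR_j>\lambda/2\}\ll R^{-2}\lambda^{-6}.
\]

As in the proof of Lemma \ref{LmFourth},
\[
\iint\sup_x|B_{M_j}|^4\,d\a\,d\beta\ll H^{-3}N^{-2}\cN',
\]
where $\cN'$ counts the solutions of \eqref{System} that also satisfy $U=V$, in the notation of Section \ref{SSCount}. By \eqref{Factor} these solutions have $F(y,z)=0$. Those with $y=z=0$ number $O(H^3N)$. The others occur only when $h_1h_2h_3h_4$ is a square. By the divisor bound there are $O(H^{2+1/8})$ such quadruples, and each gives $O(N^2)$ solutions. Hence the double integral is $O(H^{-7/8})$, and
\[
\mes\Big\{\max_j\sup_x|B_{M_j}|>\lambda/2\Big\}\ll RH^{-7/8}\lambda^{-4}\ll H^{-1/8}\lambda^{-6},
\]
because $\lambda^2\ll H^{1/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{ThBeta}.}
The argument of Section \ref{SSFourier}, with Proposition \ref{PrBlock6} in place of Proposition \ref{PrBlock}, gives $[\max_{M\le N}D_M(\a,\beta)]_6\ll\sqrt N$. The convergence case follows from the Borel--Cantelli lemma as in Section \ref{SSMain}. The divergence case follows from $|S_N(\a,\beta)|\le4D_N(\a,\beta)$ and the theorem of Fedotov and Klopp quoted in the introduction. \hfill$\Box$

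\end{document}
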